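# A localization–delocalization transition at fixed band width for antisymmetric random band matrices in every dimension $d\ge2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Wegner orbital model of symmetry class D at zero energy, with $W$ orbitals per site and hopping variance $\alpha$. In every dimension $d\ge2$, the Green function decays exponentially when $\alpha W$ is small and does not decay when $\alpha W$ is large. Both statements are uniform in the volume. For $d=2$ this proves the absence of localization predicted for the "thermal metal". For $d\ge3$ we also prove that the zero mode is extended, with inverse participation ratio of optimal order. The proof applies the Grassmann duality for averaged determinants to a Kac–Rice Jacobian.

## 1. Introduction

### The model

Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$ with $d\ge2$ and $L\ge3$. Fix $0<\alpha\le 1/(4d)$ and put
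$$S_{xx}=1,\qquad S_{xy}=\alpha\ \text{ if }x\sim y,\qquad S_{xy}=0\ \text{ otherwise}.$$
Attach a block of $N_x$ indices to each site $x$, and write $N=(N_x)$, $|N|=\sum_xN_x$. Let $A$ be a real antisymmetric matrix whose entries above the diagonal are independent centred Gaussians, with variance $S_{xy}$ in the block $A_{xy}$.

The Hermitian block band matrix $H_\Lambda=iA$ is the class D version of Wegner's orbital model. Unless stated otherwise, $N_x=W$ for all $x$. The relevant parameter is
$$\beta=\alpha W .$$
For a vector $u$ with blocks $u_x$, put
$$w_x=\|u_x\|^2,\qquad v_x=\sum_yS_{xy}w_y\ \ge\ w_x .$$
Constants $c,C>0$ depend only on $d$.

### Previous results

Random band matrices in $d\ge3$ are conjectured to have extended states as soon as the band width exceeds a constant. The one-dimensional theory is now well understood [YY, Dr, GR]. In higher dimensions, the known delocalization theorems require the block size to grow with the volume. They concern the standard ensembles and cover all bulk energies.

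* Dubova, Yang, Yau and Yin treat $W\ge L^\epsilon$ in $d=2$ [D1] and in $d\ge3$ [D2].
* Lai and Yang [LY] reach block size $W=(\log L)^{2+\epsilon}$ in $d=2$.

At fixed parameters, Disertori, Spencer and Zirnbauer [DSZ] proved a delocalized phase in $d\ge3$ for the $H^{2|2}$ sigma model, a simplified substitute for band matrices. For the Anderson model, two recent preprints [O1, O2] announce absolutely continuous spectrum at weak disorder in $d\ge3$, and pure point spectrum at every disorder in $d=2$. As noted in [LY], a quantitative description of those extended states remains open. Localization for orbital models at weak hopping is due to Peled, Schenker, Shamis and Sodin [PSSS].

Class D is expected to differ from the Anderson model in two dimensions. Senthil and Fisher [SF] and Bocquet, Serban and Zirnbauer [BSZ] predicted a delocalized phase at zero energy, called the thermal metal; see also [Ch]. To my knowledge, such a phase has not been established rigorously.

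### Results

**Theorem 1.** Let $d\ge2$ and let $W$ be even. Let $x,y\in\Lambda$, and let $e$ be a unit vector in block $x$. The following hold for every $L$.

(a) If $\beta\le c$, then $\mathbb E\|(A^{-1}e)_y\|^{1/2}\le C\exp(-|x-y|)$.

(b) If $\beta\ge C$, then
$$\mathbb P\big(\|(A^{-1}e)_y\|\ge c\big)\ge c,\qquad \mathbb E\,\|A^{-1}e\|^{-1}\le CL^{-d/2},$$
and for every set $B\subset\Lambda$,
$$\mathbb E\,\frac{\|1_BA^{-1}e\|^2}{\|A^{-1}e\|^2}\le C\Big(\frac{|B|}{L^d}\Big)^{1/2}.$$

If $|N|$ is odd, then $A$ almost surely has a one-dimensional kernel, the *zero mode*. This happens, for example, when $W$ and $L$ are odd, or when $W$ is even and one orbital is removed. Put $R_L=1$ for $d\ge3$ and $R_L=\log L$ for $d=2$.

**Theorem 2.** Let $\beta\ge C$, let $|N_x-W|\le1$ for all $x$, and let $|N|$ be odd. The normalized zero mode $u$ satisfies
$$\mathbb E\,(w_x/w_y)^k\le C^k,\qquad \mathbb E\,(L^dw_x)^{\pm k}\le C^k$$
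for all $x,y$ and all integers $1\le k\le c\beta/R_L$. In particular, for $d\ge3$ and every $L$,
$$\mathbb E\sum_iu_i^4\le \frac{C}{|N|},$$
and with probability at least $1-L^{-d}$,
$$cL^{-d-C/\beta}\le w_x\le CL^{-d+C/\beta}\quad\text{for all }x .$$

Let $H$ be the same model on $\ell^2(\mathbb Z^d;\mathbb C^W)$. Its entries at $x$ are almost surely $O(\sqrt{\log(2+|x|)})$, so it is essentially self-adjoint on finitely supported vectors by Carleman's criterion.

**Corollary 3.** Let $W$ be even and $\beta\ge C$.

(a) For $d\ge2$, there are no $s\in(0,1)$ and $K,\mu>0$ such that $\mathbb E\|(H-i\eta)^{-1}_{yx}\|^s\le K\exp(-\mu|x-y|)$ for all $x,y$ and all $\eta\in(0,1)$.

(b) For $d\ge3$, $p>0$ and a unit vector $e$ in block $0$, there is $c'>0$ such that for all large $T$,
$$\frac2T\int_0^\infty \exp(-2t/T)\ \mathbb E\sum_y|y|^p\,\|(\exp(-itH)e)_y\|^2\,dt\ \ge\ c'\,T^{p/(4d)-4}.$$

Theorem 1(b), Theorem 2 and Corollary 3 are the new results. They hold with $W$ and $\alpha$ fixed as $L\to\infty$. Theorem 1(a) adapts [AM, PSSS] and shows that the condition $\alpha W\ge C$ is optimal up to the constant.

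The results concern zero energy in class D. They do not settle the bulk conjecture for the GUE or GOE band ensembles, and they do not prove the predicted logarithmic growth of the conductance in $d=2$.

### Method

The starting idea is that of T. Shcherbina [Sh]. A Grassmann integral and a Hubbard–Stratonovich transformation turn an averaged product of determinants into a spin system, and mean-field behaviour follows when these spins order. In [Sh] the spins live on $Sp(2)/(Sp(1)\times Sp(1))$, and order is proved in one dimension for a growing band width.

We apply this duality to the Jacobian in the Kac–Rice formula for the zero mode. Kac–Rice formulas for eigenvectors were used in [F, FSS], and for one-dimensional non-Hermitian block matrices in [Han]. Here the Jacobian is the square of a Pfaffian, and the dual spin is a real scalar. Its symmetry is $\mathbb Z_2$, as anticipated in [BSZ, GRV]. A Peierls argument therefore gives order in all $d\ge2$, uniformly in the shape of the eigenvector. This yields Theorem 1(b).

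For Theorem 2 we combine a Ward identity with a resistance bound, a strategy taken from [DSZ]. In our setting the resulting inequality closes by Hölder's inequality, with no induction on scales.

Throughout, block sizes satisfy $|N_x-W|\le4$. Except in the proof of Theorem 1(a), $\beta$ is large, and hence so is $W\ge4d\beta$. We write $\delta_x$ for the unit vectors of $\mathbb Z^\Lambda$ and fix a site $o$.

## 2. The law of the zero mode

### 2.1. A positive Grassmann functional

Fix $w\in(0,\infty)^\Lambda$. Define positive semidefinite matrices $\Theta_x$ on $\mathbb R^\Lambda$ by
$$f\cdot\Theta_xf=\min_{a\in\mathbb R}\sum_yS_{xy}w_y(f_y-a)^2. \tag{1}$$
Thus $\Theta_x$ is the covariance of independent centred Gaussians with variances $(S_{xy}w_y)_y$, conditioned to have sum zero. Its rank is at most $2d$.

Let $J$ be an antisymmetric $\Lambda\times\Lambda$ matrix with independent centred Gaussian entries of variance $S_{xy}w_xw_y$ above the diagonal, conditioned on $J\mathbf 1=0$.

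Take Grassmann variables $\bar\psi_x,\psi_x$ for $x\ne o$, and set $\bar\psi_o=\psi_o=0$. We normalize Grassmann integrals by $\int \exp(\bar\psi\cdot B\psi)=\det B$. Put
$$\langle F\rangle=\mathbb E_J\int \exp(\bar\psi\cdot J\psi)\,F,\qquad X_x=\bar\psi\cdot\Theta_x\psi,\qquad \Delta_{xy}=(\bar\psi_x-\bar\psi_y)(\psi_x-\psi_y).$$
The rank bound gives $X_x^{2d+1}=0$.

Let $\mathcal P$ be the cone of nonnegative linear combinations of products $\prod_{i=1}^k(b_i\cdot\bar\psi)(b_i\cdot\psi)$, with $k\ge0$ and real vectors $b_i$. It is closed under multiplication and contains $\bar\psi\cdot\Theta\psi$ for every $\Theta\ge0$.

**Lemma 4.**

(a) If $F\in\mathcal P$, then $\langle F\rangle\ge0$. A product as above has $\langle\cdot\rangle=0$ unless $k\equiv|\Lambda|-1\pmod 2$.

(b) If $F\in\mathcal P$, $R>0$ and $bb^T\le R\,\Theta$, then
$$\big\langle (b\cdot\bar\psi)(b\cdot\psi)\,F\exp(\bar\psi\cdot\Theta\psi)\big\rangle\le R\,\big\langle F\exp(\bar\psi\cdot\Theta\psi)\big\rangle .$$

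*Proof.* (a) Delete the coordinate $o$, and let $B$ have rows $b_i$. The integral of the product is the coefficient of $s_1\cdots s_k$ in $\det(J+\sum s_ib_ib_i^T)$. This coefficient equals
$$\det\begin{pmatrix}J&-B^T\\ B&0\end{pmatrix}.$$
A real antisymmetric determinant is nonnegative, and it vanishes in odd dimension.

(b) Put $\Delta=(b\cdot\bar\psi)(b\cdot\psi)$. Since $\Delta^2=0$,
$$(1-\Delta/R)\exp(\bar\psi\cdot\Theta\psi)=\exp\big(\bar\psi\cdot(\Theta-bb^T/R)\psi\big)\in\mathcal P .$$
Now apply (a). ∎

### 2.2. The dual field

Let $\phi$ be the centred real Gaussian field on $\Lambda$ with covariance $S$. Define
$$P_N(w)=\mathbb E_\phi\Big\langle\prod_z(\phi_z+X_z)^{N_z-1}\Big\rangle,\qquad Q_{xy}(w)=\mathbb E_\phi\Big\langle\Delta_{xy}\prod_z(\phi_z+X_z)^{N_z-1}\Big\rangle. \tag{2}$$

If $u\neq0$ and $Bu=B^Tu=0$, the adjugate of $B$ is a multiple of $uu^T$. Write $\operatorname{adj}B=\mathfrak d_u(B)\,uu^T$. When $u_i=1$, the number $\mathfrak d_u(B)$ is the minor of $B$ with row and column $i$ deleted.

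**Lemma 5.** Fix $u$ with all $w_x>0$. Let $\Sigma$ be the covariance of $Au$, and write $\mathbb E_u=\mathbb E[\,\cdot\mid Au=0]$.

(a) $\mathfrak d_u(\Sigma)=D(w)\prod_xv_x^{N_x-1}$, where $D$ does not depend on $N$ and
$$D(w)\ge\alpha^{|\Lambda|-1}\|u\|^{-4}\prod_xw_x.$$

(b) $\mathbb E_u\,\mathfrak d_u(A)=P_N/\prod_zw_z$.

(c) Let $|N|$ be even. Then
$$\Big(\prod_zw_z\Big)\,\mathbb E_u\,\mathfrak d_u(A+bb^T)=\begin{cases}P_{N-\delta_x}&\text{if $b$ is a unit vector in block $x$ with }b\perp u,\\ Q_{xy}&\text{if }b=u_x/w_x-u_y/w_y.\end{cases}$$

*Proof.* The law of $A$ is invariant under conjugation by $\prod_xO(N_x)$. We may therefore assume that $u_x$ is $\sqrt{w_x}$ times the first basis vector of block $x$. Call these indices *special* and the others *ordinary*.

For an ordinary index $i$ in block $x$, the variable $(Au)_i$ has variance $v_x$. It involves only the entries joining $i$ to special indices. The special components of $Au$ involve only entries joining two special indices. All these groups of entries are disjoint.

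Multiply the special rows and columns by $\sqrt{w_x}$. This multiplies $\mathfrak d$ by $\prod w_x$ and turns the null vector into the indicator of the special indices.

The special block of $\Sigma$ becomes the graph Laplacian with conductances $\alpha w_xw_y$. By the matrix-tree theorem,
$$D(w)\prod_xw_x=\sum_{\text{spanning trees }T}\ \prod_{xy\in T}\alpha w_xw_y .$$
Keeping only one Hamiltonian path gives (a).

Conditionally on $Au=0$, the rescaled $A$ has the form
$$\begin{pmatrix}J&-Y^T\\ Y&Z\end{pmatrix}.$$
Here $J$, $Z$ and the rows $Y_i$ are independent. The matrix $J$ is as in §2.1, a row $Y_i$ in block $x$ has covariance $\Theta_x$, and $Z$ has its original law.

Delete the special index of $o$ and write the determinant as a Grassmann integral. Use variables $\bar\chi_i,\chi_i$ for the ordinary indices, and put $\mathsf n_x=\sum_{i\in x}\bar\chi_i\chi_i$. Direct expansion gives
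$$\mathbb E\exp\big(\bar\chi_i(Y_i\cdot\psi)-(Y_i\cdot\bar\psi)\chi_i\big)=1+\bar\chi_i\chi_iX_x=\exp(\bar\chi_i\chi_iX_x)$$
and
$$\mathbb E\exp(\bar\chi\cdot Z\chi)=\exp\Big(\tfrac12\sum_{x,y}S_{xy}\mathsf n_x\mathsf n_y\Big)=\mathbb E_\phi\exp\Big(\sum_x\phi_x\mathsf n_x\Big).$$
The last step is the Hubbard–Stratonovich transformation. Integrating over $\bar\chi,\chi$ now produces $\prod_x(\phi_x+X_x)^{N_x-1}$, which proves (b).

For even $|N|$ we have $\mathfrak d_u(A)=0$. In the first case of (c) we may take $b$ to be an ordinary basis vector, and adding $bb^T$ amounts to deleting that index. In the second case the rescaled $b$ is $\delta_x-\delta_y$, which inserts $\Delta_{xy}$. ∎

### 2.3. The Kac–Rice formula

Fix an index $i_0$. A prime will denote deletion of this index. Let
$$U=\{u:\ u_{i_0}=1,\ w_x>0\ \text{for all }x\},\qquad \Phi(A,u)=(Au)'.$$
Since $u\cdot Au=0$, the conditions $\Phi=0$ and $Au=0$ are equivalent on $U$. Define the measure
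$$m(dA,du)=(2\pi)^{-(|N|-1)/2}\,\mathfrak d_u(\Sigma)^{-1/2}\ \mathbb P(dA\mid Au=0)\,du .$$

The prefactor is the density at $0$ of the Gaussian vector $\Phi(\cdot,u)$, which is nondegenerate by Lemma 5(a). Let $\delta^{(\epsilon)}$ be an approximate identity. By Gaussian regression, for continuous compactly supported $F$,
$$\int F\,dm=\lim_{\epsilon\to0}\ \mathbb E\int_UF(A,u)\,\delta^{(\epsilon)}(\Phi(A,u))\,du. \tag{3}$$

Call $t=(\log(w_x/w_o))_{x\ne o}$ the *profile* of $u$. Suppose $f\ge0$ depends only on $w$ and is homogeneous of degree $-|N|$ in $u$. Then
$$\int_Uf\,du=2^{-|\Lambda|}\int f\ \prod_x|\mathbb S^{N_x-1}|\,w_x^{N_x/2}\ dt. \tag{4}$$
Indeed, both sides are half the integral of $f$ over $\{u\in\mathbb R^{|N|}:0\le\log\|u\|\le1\}$. Put
$$\Gamma_N(w)=2^{-|\Lambda|}(2\pi)^{-(|N|-1)/2}D(w)^{-1/2}\prod_x|\mathbb S^{N_x-1}|\,w_x^{N_x/2-1}v_x^{-(N_x-1)/2}.$$
The formula for the area of a sphere gives
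$$\frac{\Gamma_{N-\delta_x}}{\Gamma_N}=\gamma_x\Big(\frac{v_x}{w_x}\Big)^{1/2},\qquad c\sqrt W\le\gamma_x\le C\sqrt W, \tag{5}$$
where $\gamma_x$ depends only on $N_x$.

**Proposition 6.** For odd $|N|$, the profile of the zero mode has law $\sigma_N=\Gamma_NP_N\,dt$. Its density is at most $K\prod_x(w_x/v_x)^{(N_x-1)/2}$, for some finite $K=K(d,L,N,\alpha)$.

*Proof.* Delete any one index and list the others block by block along a Hamiltonian path. Pairing consecutive indices shows that the corresponding Pfaffian is a nonzero polynomial. Up to sign, these Pfaffians are the coordinates of a null vector. So almost surely $\det A'>0$, and the kernel is spanned by a unique $u(A)\in U$.

The map $u\mapsto\Phi(A,u)$ is affine with linear part $A'$. Changing variables in (3) shows that $(A,u(A))$ has law $\det A'\,dm=\mathfrak d_u(A)\,dm$. The function $\mathfrak d_u(\Sigma)^{-1/2}\,\mathbb E_u\mathfrak d_u(A)$ has degree $(2-|N|)-2=-|N|$. Lemma 5 and (4) now give the formula.

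For the bound, note that $\mathfrak d_u(A)=\|u\|^{-2}\operatorname{Tr}\operatorname{adj}A$. The expectation $\mathbb E_u\operatorname{Tr}\operatorname{adj}A$ is bounded in $u$, because all conditional variances are at most $1$. Combine this with the lower bound on $D$. ∎

## 3. Order in the dual field

The following proposition is the main estimate. It is uniform in $L$ and in $w$.

**Proposition 7.** Let $\beta\ge C$ and $w\in(0,\infty)^\Lambda$.

(a) If $|N|$ is even, then $P_{N-\delta_x}\le CP_{N-\delta_y}$ for all $x,y$.

(b) If $|N|$ is odd, then $P_N\le CW\,P_{N-2\delta_x}$ for all $x$.

(c) For $x\ne y$ there are numbers $\kappa_z\ge0$, depending only on $x,y,L,d$, with $\sum_z\kappa_z\le CR_L$, such that for even $|N|$,
$$Q_{xy}\le\frac C\alpha\,P_{N-\delta_x}\sum_z\frac{\kappa_z}{w_z}.$$

We use multi-index notation. Put $M_z=N_z-1$ and $h(n)=\mathbb E\prod_z\phi_z^{n_z}$. Expanding (2) gives
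$$P_N=\sum_j\binom Mj h(M-j)\,\langle X^j\rangle,\qquad Q_{xy}=\sum_j\binom Mj h(M-j)\,\langle\Delta_{xy}X^j\rangle, \tag{6}$$
where $j\in\{0,\dots,2d\}^\Lambda$. Every term is nonnegative, and $h$ does not depend on $w$.

Call $n$ *admissible* if $|n|$ is even and $|n_z-W|\le W/20$ for all $z$. Only admissible exponents contribute to (6).

### 3.1. A cluster representation

The construction is in the spirit of the Fortuin–Kasteleyn and Edwards–Sokal representations [ES].

Call each edge and each site a *colour*. Give a colour $a$ the weight $s_a=\alpha$ if it is an edge, and $s_a=1-2d\alpha\ge\frac12$ if it is a site. Let $E_x$ consist of the site $x$ and the $2d$ edges at $x$, so that $\sum_{a\in E_x}s_a=1$. Then we can realize
$$\phi_x=\sum_{a\in E_x}\xi_a,\qquad \xi_a\sim\mathcal N(0,s_a)\ \text{independent}.$$

Write $\xi_a=\vartheta_ar_a$ with $\vartheta_a=\pm1$ and $r_a>0$, and put $\rho_x=\sum_{a\in E_x}r_a$. For an integer $n$,
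$$\phi_x^n=\rho_x^n\sum_{I\subset E_x}\pi_x^n(I)\,\vartheta^I,\qquad \vartheta^I=\prod_{a\in I}\vartheta_a.$$
Here $\pi_x^n$ is the law of the set of colours drawn an odd number of times in $n$ independent draws with probabilities $r_a/\rho_x$. Let $\upsilon^n$ be the uniform law on $\{I\subset E_x:|I|\equiv n \bmod 2\}$.

Call $x$ *good* if $s_a\sqrt W/5\le r_a\le3\sqrt W$ for all $a\in E_x$. At a good site,
$$c\sqrt W\le\rho_x\le C\sqrt W,\qquad r_a/\rho_x\ge c\alpha. \tag{7}$$
Hence $|\phi_x/\rho_x|\le1-c\alpha$ unless $\vartheta$ is constant on $E_x$. Fourier inversion on $\{\pm1\}^{E_x}$ gives, for $n\ge W/2$,
$$(1-\eta)\upsilon^n\le\pi_x^n\le(1+\eta)\upsilon^n,\qquad \eta=C\exp(-c\beta). \tag{8}$$

Put $q_x=(1-\eta)1\{x\text{ good}\}$. By (8) we can write
$$\pi_x^n=q_x\upsilon^n+(1-q_x)\tilde\pi_x^n,$$
where $\tilde\pi_x^n$ is a probability measure on $\{|I|\equiv n\}$.

Given $r$, declare the sites *open* independently with probabilities $q_x$, and *closed* otherwise. Let $O$ be the set of open sites and $\omega=(r,O)$. Put $\hat\pi_x^n=\upsilon^n$ at open sites and $\hat\pi_x^n=\tilde\pi_x^n$ at closed sites. Then
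$$h(n)=\mathbb E_\omega\big[\rho^n\,\Pi_\omega(n)\big],\qquad \Pi_\omega(n)=\mathbb E_\vartheta\prod_x\sum_I\hat\pi_x^{n_x}(I)\vartheta^I\ \ge0. \tag{9}$$

The factor of an open site $x$ is $\vartheta_x^{n_x}1\{\vartheta\text{ is constant on }E_x\}$. Neighbouring sites share a colour, so all signs on a connected open set must agree. This observation and a global sign flip give:

**(P)** *If $\mathcal C\subset O$ is connected, then $\Pi_\omega(n)$ depends on $(n_z)_{z\in\mathcal C}$ only through the parity of their sum. Moreover, $\Pi_\omega(n)=0$ if $|n|$ is odd.*

For admissible $n$, let $\mathbb P_n$ be the law of $\omega$ weighted by $\rho^n\Pi_\omega(n)/h(n)$.

**Lemma 8.** For admissible $n$ and $B\subset\Lambda$, we have $\mathbb P_n(B\cap O=\emptyset)\le\varepsilon^{|B|}$, where $\varepsilon=C\exp(-c\beta)$.

*Proof.* Place $n_x$ points at each site $x$. Expanding the product in $h(n)$ amounts to colouring each point at $x$ with a colour from $E_x$. If $k_a$ points receive colour $a$, the weight is $\prod_ar_a^{k_a}1\{k_a\text{ even}\}$. For even $k$ we have $\mathbb Er_a^k=s_a^{k/2}(k-1)!!$, which counts weighted pairings. Therefore $\mathbb P_n$ can be sampled in four steps.

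1. Choose a perfect matching of the points. A pair joining sites $x$ and $y$ has weight $S_{xy}$.
2. Give each pair across an edge the colour of that edge. Independently give each pair inside $x$ the colour $a\in E_x$ with probability $s_a$.
3. Independently choose $r_a^2\sim s_a\chi^2_{k_a+1}$.
4. Independently open each $x$ with probability $q_x\upsilon^{n_x}(I_x)/\pi_x^{n_x}(I_x)$, where $I_x$ is the set of colours occurring an odd number of times at $x$.

We examine each step at a site $x$, assuming that the earlier steps succeeded there.

*Step 1.* Let $m_{xy}$ be the number of pairs across the edge $xy$, and $\ell_x$ the number of pairs inside $x$. Their law is proportional to
$$\prod_{xy}\frac{\alpha^{m_{xy}}}{m_{xy}!}\prod_x\frac1{2^{\ell_x}\ell_x!},\qquad\text{subject to }\ 2\ell_x+\sum_{y\sim x}m_{xy}=n_x.$$
Fix the counts on all other edges. Lowering $m=m_{xy}\ge2$ by two multiplies the weight by
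$$\frac{m(m-1)}{4\alpha^2(\ell_x+1)(\ell_y+1)}\ge\frac{(m-1)^2}{(1.05\,\beta)^2}.$$
This exceeds $1.4$ when $m\ge1.25\beta+1$. So the conditional probability that $m_{xy}>1.5\beta$ is at most $C\exp(-c\beta)$.

Step 1 succeeds at $x$ if $m_{xy}\le1.5\beta$ for all $y\sim x$. In that case $2\ell_x\ge0.95W-3d\alpha W\ge W/5$.

*Step 2.* It succeeds at $x$ if each $a\in E_x$ is given to at least $s_aW/20$ of the pairs inside $x$. By the Chernoff bound, it fails with probability at most $C\exp(-c\beta)$. On success, $s_aW/10\le k_a\le2.1W$.

*Step 3.* It succeeds at $x$ if each of the $2d+1$ chi-square variables is within a factor $2$ of its mean. It fails with probability at most $C\exp(-c\beta)$. On success, $x$ is good.

*Step 4.* By (8), a good site stays closed with probability at most $2\eta$.

Choose $B'\subset B$ with no two sites adjacent and $|B'|\ge|B|/(2d+1)$. The sets $E_x$ for $x\in B'$ are disjoint, so the conditional bounds above multiply. Summing over the first failed step at each site bounds the probability by $(4C\exp(-c\beta))^{|B'|}$. ∎

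### 3.2. Resistance of the open cluster

**Lemma 9.** Suppose a random set $O$ satisfies $\mathbb P(B\cap O=\emptyset)\le\varepsilon^{|B|}$ for all $B$, with $\varepsilon\le c$. For $x\neq y$ there are $\kappa_z\ge0$, depending only on $x,y,L,d$, with $\sum\kappa_z\le CR_L$, such that for each $w$ the following event $\mathcal G$ has probability at least $1/2$:

the sites $x,y$ lie in the same component $\mathcal C$ of $O$, and
$$(f_x-f_y)^2\le\frac1\alpha\Big(\sum_z\frac{\kappa_z}{w_z}\Big)\sum_{z\in\mathcal C}f\cdot\Theta_zf\qquad\text{for all }f\in\mathbb R^\Lambda. \tag{10}$$

*Proof.* By the Fourier formula for the Green function, the effective resistance between $x$ and $y$ in $\Lambda$ is at most $CR_L$. The unit current is acyclic, so it is the average of the unit flows along a random simple path $\gamma$ from $x$ to $y$. Hence $p_z=\mathbb P_\gamma(z\in\gamma)$ satisfies $\sum p_z^2\le CR_L$.

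Call two sites $*$-adjacent if their $\ell^\infty$ distance is $1$. Let $K_z$ be the $*$-component of closed sites containing $z$; it is empty if $z$ is open. Counting lattice animals gives $\mathbb P(|K_z|\ge k)\le(C\varepsilon)^k\le4^{-k}$. For small $\varepsilon$, a union bound shows that
$$\mathcal E=\{|K_z|\le\operatorname{dist}_\infty(z,\{x,y\})\ \text{for all }z\}$$
has probability at least $3/4$.

We use the following boundary-connectivity theorem [T]. If $K\subset\mathbb Z^d$ is finite and $*$-connected, then the sites that are $*$-adjacent to $K$ and lie in the infinite component of $\mathbb Z^d\setminus K$ form a nearest-neighbour connected set.

On $\mathcal E$, the sites $x,y$ are open. Every closed component $K$ has $|K|\le L/2$, so it lifts to a finite closed component of the periodic configuration on $\mathbb Z^d$. That lift lies in a cube containing no lift of $x$ or $y$.

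Suppose a path from $x$ to $y$ meets $K$. The site before its first visit is joined to $x$ outside $K$, and the site after its last visit is joined to $y$ outside $K$. By the theorem, these two sites can be joined through open sites $*$-adjacent to $K$.

Make this detour for each $K$ in turn and erase loops. This turns $\gamma$ into a simple open path $\gamma'$. The probabilities $p'_z=\mathbb P_\gamma(z\in\gamma')$ satisfy
$$p'_z\le\sum_{z'}p_{z'}\,1\{|K_{z'}|\ge|z-z'|_\infty\}.$$
Minkowski's inequality and Young's convolution inequality give
$$\mathbb E[1_{\mathcal E}\,p_z'^2]\le\kappa_z^0:=\Big(\sum_{z'}p_{z'}2^{-|z-z'|_\infty}\Big)^2,\qquad \sum_z\kappa^0_z\le CR_L .$$
By Markov's inequality, with probability at least $1/2$ the event $\mathcal E$ holds and $\sum p_z'^2/w_z\le4\sum\kappa_z^0/w_z$.

For $z\sim z'$, formula (1) and the Cauchy–Schwarz inequality give
$$(f_z-f_{z'})^2\le\alpha^{-1}(w_z^{-1}+w_{z'}^{-1})\,f\cdot\Theta_zf .$$
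Averaging over $\gamma'$ gives
$$|f_x-f_y|\le\sum_{\text{edges }zz'\subset\mathcal C}\min(p'_z,p'_{z'})\,|f_z-f_{z'}|.$$
Another application of Cauchy–Schwarz yields
$$(f_x-f_y)^2\le\frac{4d^2}\alpha\Big(\sum_z\frac{p_z'^2}{w_z}\Big)\sum_{z\in\mathcal C}f\cdot\Theta_zf .$$
Take $\kappa_z=16d^2\kappa_z^0$. ∎

### 3.3. Proof of Proposition 7

The event $\mathcal G$ does not depend on $n$. By Lemmas 8 and 9, for every admissible $n$,
$$h(n)\le2\,\mathbb E_\omega[1_{\mathcal G}\,\rho^n\,\Pi_\omega(n)]. \tag{11}$$

**Parts (a) and (b).** On $\mathcal G$, property (P) gives
$$\Pi_\omega(n)=\Pi_\omega(n+\delta_x-\delta_y)=\Pi_\omega(n-2\delta_x).$$
Together with (7), (9) and (11), this gives
$$h(n)\le C\,h(n+\delta_x-\delta_y),\qquad h(n)\le CW\,h(n-2\delta_x).$$
Since $j_z\le2d$, changing $M_z$ by at most two changes $\binom{M_z}{j_z}$ by a bounded factor. Now compare the sums (6) term by term.

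**Part (c).** On $\mathcal G$ put $\bar\Pi_\omega(n)=\Pi_\omega(n)+\Pi_\omega(n-\delta_x)$. By (P), this does not depend on $(n_z)_{z\in\mathcal C}$. Therefore
$$V_\omega:=\sum_j\binom Mj\rho^{M-j}\,\bar\Pi_\omega(M-j)\,X^j=F_\omega\prod_{z\in\mathcal C}(\rho_z+X_z)^{M_z}$$
for some $F_\omega\in\mathcal P$. By (6) and (11),
$$Q_{xy}\le2\,\mathbb E_\omega[1_{\mathcal G}\langle\Delta_{xy}V_\omega\rangle]. \tag{12}$$

Let $\lambda=c\sqrt W$ with $c$ small. For $z\in\mathcal C$ and $k\le2d$, the coefficient of $X^k$ in $\exp(-\lambda X)(\rho_z+X)^{M_z}$ is
$$\sum_{i=0}^k\frac{(-\lambda)^i}{i!}\binom{M_z}{k-i}\rho_z^{M_z-k+i}.$$
The ratio of the absolute values of consecutive terms is at most $2d\lambda\rho_z/(M_z-2d)\le1$, by (7). So this alternating sum is nonnegative. Since $X_z^{2d+1}=0$, we obtain
$$V_\omega=F'_\omega\exp\Big(\lambda\sum_{z\in\mathcal C}X_z\Big),\qquad F'_\omega\in\mathcal P .$$
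Lemma 4(b) and (10) now give
$$\langle\Delta_{xy}V_\omega\rangle\le\frac1{\alpha\lambda}\Big(\sum_z\frac{\kappa_z}{w_z}\Big)\langle V_\omega\rangle. \tag{13}$$

If $\langle X^j\rangle\ne0$, then $|j|\equiv|\Lambda|-1$. Since $|N|$ is even, $|M-j|$ is then odd, so $\bar\Pi_\omega(M-j)=\Pi_\omega(M-\delta_x-j)$. Using $\rho_x\le C\sqrt W$ on $\mathcal G$, together with (6) and (9), we get
$$\mathbb E_\omega[1_{\mathcal G}\langle V_\omega\rangle]\le C\sqrt W\,P_{N-\delta_x}.$$
Combining this with (12) and (13) proves (c). ∎

## 4. Proof of Theorem 1

For even $|N|$, write $\sigma_x=\sigma_{N-\delta_x}$ and $\nu_x=(w_x/v_x)^{1/2}\sigma_x$. By Proposition 6, (5) and Proposition 7(a),
$$\nu_x=\gamma_x\Gamma_NP_{N-\delta_x}\,dt,\qquad \nu_x\le\sigma_x,\qquad \nu_x\le C\nu_y\quad\text{for all }x,y. \tag{14}$$
Thus, up to a local factor, the law of the zero mode hardly depends on which orbital was removed.

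### Part (b)

Let $N_z=W$ for all $z$. By (5) and Proposition 7(b), we have $\sigma_{N-3\delta_x}\ge c\,(v_x/w_x)\,\sigma_x$. Since $\sigma_{N-3\delta_x}$ is a probability measure,
$$\int\frac{v_x}{w_x}\,d\sigma_x\le C. \tag{15}$$
For any function $f\ge0$ of the profile, (14), (15) and Cauchy–Schwarz give
$$\int f\,d\sigma_x=\int f\Big(\frac{v_x}{w_x}\Big)^{1/2}d\nu_x\le C\Big(\int f^2\,d\sigma_y\Big)^{1/2}. \tag{16}$$

By orthogonal invariance we may take $e$ to be a basis vector $e_i$. Let $u$ be the normalized zero mode of $A$ with index $i$ deleted, extended by $u_i=0$. It is independent of row $i$, and its profile has law $\sigma_x$. We have $Au=\sqrt{v_x}\,\zeta\,e_i$, where $\zeta$ is a standard Gaussian independent of $u$. Hence
$$A^{-1}e=\frac u{\sqrt{v_x}\,\zeta}. \tag{17}$$

The symmetry $z\mapsto x+y-z$ and (16) give
$$\sigma_x(w_x\ge w_y)\le C\,\sigma_y(w_x\ge w_y)^{1/2}=C\,\sigma_x(w_y\ge w_x)^{1/2}.$$
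The two $\sigma_x$-probabilities sum to at least one, so $\sigma_x(w_y\ge w_x)\ge c$. By (15) and Markov's inequality, $\sigma_x(w_y\ge c\,v_x)\ge c$ with a smaller $c$. Together with (17), this proves the first claim.

Normalize $\sum_zw_z=1$. Translation invariance gives $L^{-d}\sum_y\int w_z\,d\sigma_y=L^{-d}$ for each $z$. Square (16) and average over $y$. The choice $f=\sqrt{v_x}$ gives the second claim. The choice $f=\sum_{z\in B}w_z$, for which $f^2\le f$, gives the third. ∎

### Part (a)

Let $K$ be a fixed real antisymmetric $W\times W$ matrix and $b$ a fixed vector. We claim that
$$\mathbb E\|(A_{xx}+K)^{-1}b\|^{1/2}\le C\|b\|^{1/2}. \tag{18}$$
By scaling and rotation, take $b=e_1$. The submatrix without index $1$ has odd size, so it has a unit null vector $u$ independent of the first row. Then $(A_{xx}+K)u=(\zeta+a)e_1$, where $\zeta$ is a standard Gaussian independent of $a$. Since $\sup_a\mathbb E|\zeta+a|^{-1/2}<\infty$, the claim follows.

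For $V\subset\Lambda$, let $G^V$ be the inverse of the restriction of $A$ to $V$. It exists almost surely because $W$ is even. By the Schur complement formula, $G^V_{yy}=(A_{yy}+K)^{-1}$, with $K$ antisymmetric and independent of $A_{yy}$. For $y\ne x$,
$$G^V_{yx}e=-G^V_{yy}\sum_{z\in V,\ z\sim y}A_{yz}\,G^{V\setminus y}_{zx}e .$$
The block $A_{yz}$ is independent of $G^{V\setminus y}$, and $\mathbb E\|A_{yz}b\|^2=\beta\|b\|^2$ for fixed $b$. So (18) gives
$$\mathbb E\|G^V_{xx}e\|^{1/2}\le C,\qquad \mathbb E\|G^V_{yx}e\|^{1/2}\le C\beta^{1/4}\sum_{z\in V,\ z\sim y}\mathbb E\|G^{V\setminus y}_{zx}e\|^{1/2}.$$
If $2dC\beta^{1/4}\le\exp(-1)$, induction on $|V|$ proves (a). ∎

## 5. A Ward identity and the proof of Theorem 2

**Proposition 10.** Let $|N|$ be even, $x\ne y$, and let $k\ge0$ be an integer. Then, as an identity in $[0,\infty]$,
$$\begin{aligned}(N_y-1)\int\Big(\frac{w_x}{w_y}\Big)^{k+1}P_{N-\delta_y}\Gamma_N\,dt={}&(N_x-1)\int\Big(\frac{w_x}{w_y}\Big)^kP_{N-\delta_x}\Gamma_N\,dt\\&+(2k+1)\int\Big(\frac{w_x}{w_y}\Big)^kw_x\,Q_{xy}\,\Gamma_N\,dt .\end{aligned}$$

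*Proof.* The matrix $A'$ has odd size. Let $p'$ be its vector of signed Pfaffian minors, so that $A'p'=0$ and $\operatorname{adj}A'=p'p'^T$. Extend it to $p=p(A)$ by $p_{i_0}=0$. If $u\in U$, $Au=0$ and $b\perp u$, then
$$(b\cdot p)^2=\det(A'+b'b'^T)=\mathfrak d_u(A+bb^T).$$

Put
$$g_z=\frac{u_z\cdot p_z}{w_z},\qquad a_z=\|p_z\|^2-w_zg_z^2 .$$
Thus $a_z$ is the squared norm of the part of $p_z$ orthogonal to $u_z$. Lemma 5(c) gives
$$\mathbb E_u\,a_z=\frac{(N_z-1)P_{N-\delta_z}}{\prod w},\qquad \mathbb E_u(g_x-g_y)^2=\frac{Q_{xy}}{\prod w}. \tag{19}$$

*An invariant flow.* Let $\Omega$ be the open set of pairs $(A,u)$ for which $u_z$ and $p_z$ are linearly independent for every $z$.

The function $P_{N-\delta_z}$ is rational in $w$, and it is not identically zero by Proposition 6. Hence, for almost every $u$, $a_z$ is a nonzero polynomial on the space $\{A:Au=0\}$. It follows that $\Omega$ has full $m$-measure.

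The flow $T_\tau(A,u)=(A,u+\tau p(A))$ preserves $\Omega$, the measure $\mathbb P(dA)\,du$ and the map $\Phi$. By (3), it preserves $m$ on $\Omega$.

*An identity on each orbit.* Along an orbit, $\dot w_z=2w_zg_z$ and $\dot g_z=a_z/w_z-g_z^2$. With $F=w_x^{k+1}w_y^{-k}$, this gives
$$\frac d{d\tau}\big[F\,(g_x-g_y)\big]=(2k+1)F(g_x-g_y)^2+F\frac{a_x}{w_x}-F\frac{a_y}{w_y}.$$
As $|\tau|\to\infty$, we have $F=O(\tau^2)$ and $g_z=\tau^{-1}+O(\tau^{-2})$. So $F\,(g_x-g_y)$ is a bounded rational function of $\tau$, and its limits at $\pm\infty$ agree. Therefore the nonnegative functions
$$\Psi_1=F\frac{a_y}{w_y},\qquad \Psi_2=F\frac{a_x}{w_x}+(2k+1)F(g_x-g_y)^2$$
have equal integrals along every orbit in $\Omega$.

*Integration.* Let $\theta(A,u)=\|p\|\,\varphi(u\cdot p/\|p\|)$, where $\varphi$ is the standard Gaussian density. Then $\int\theta\circ T_\tau\,d\tau=1$. Tonelli's theorem and the invariance of $m$ give
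$$\int\Psi_i\,dm=\int\theta\,\Big(\int\Psi_i\circ T_\tau\,d\tau\Big)dm .$$
Hence $\int\Psi_1\,dm=\int\Psi_2\,dm$.

Now insert (19). The two right-hand sides there have degrees $-2$ and $-4$ in $u$, by Lemma 5(c). So each of the three resulting integrands over $U$ has degree $-|N|$, and (4) gives the identity. ∎

**Proof of Theorem 2.** Add one index to block $o$, and now let $N$ denote the resulting block sizes. Then $|N|$ is even, and the law we want is $\sigma_o$. Put
$$\mathcal M_k=\max_{x,y}\int(w_x/w_y)^k\,d\nu_o .$$
We have $\mathcal M_0\le1$, and $\mathcal M_0\le\mathcal M_k$ by taking $x=y$.

First we check finiteness. With $t_o=0$,
$$\frac{w_x}{v_x}\le\alpha^{-1}\exp\Big(-\frac1{2d}\sum_{y\sim x}(t_y-t_x)_+\Big).$$
By Proposition 6, the density of $\sigma_o$ is at most a finite multiple of
$$\exp\Big(-\frac{W-2}{4d}\sum_{\text{edges }zz'}|t_z-t_{z'}|\Big).$$
The sum in the exponent dominates every $|t_x-t_y|$. So $\mathcal M_k<\infty$ for $k<(W-2)/(4d)$, and in particular for $k\le\beta/2$.

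Divide the Ward identity by $N_y-1$, and use (14) and Proposition 7(c). For $x\ne y$ this gives
$$\int\Big(\frac{w_x}{w_y}\Big)^{k+1}d\nu_o\le C\mathcal M_k+\frac{C(k+1)}\beta\sum_z\kappa_z\int\Big(\frac{w_x}{w_y}\Big)^k\frac{w_x}{w_z}\,d\nu_o .$$
By Hölder's inequality, the last integral is at most $\mathcal M_{k+1}$. Therefore
$$\mathcal M_{k+1}\le C\mathcal M_k+\frac{C(k+1)R_L}\beta\,\mathcal M_{k+1}.$$
For $k+1\le c\beta/R_L$ the last term can be absorbed into the left side. By induction, $\mathcal M_k\le C^k$ for all $k\le c\beta/R_L$.

Since $\sigma_o\le(v_o/w_o)\,\nu_o$, Hölder's inequality gives
$$\mathbb E(w_x/w_y)^k\le\sum_zS_{oz}\int\Big(\frac{w_x}{w_y}\Big)^k\frac{w_z}{w_o}\,d\nu_o\le2\mathcal M_{k+1}.$$
This is the first bound, after adjusting $c$ and $C$.

For $\|u\|=1$ we have
$$(L^dw_x)^{-1}=L^{-d}\sum_y\frac{w_y}{w_x},\qquad L^dw_x\le L^{-d}\sum_y\frac{w_x}{w_y}.$$
Jensen's inequality now gives the second bound.

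Let $d\ge3$. By orthogonal invariance, an index $i$ in a block $x$ of size $n$ satisfies $\mathbb Eu_i^4=3\,\mathbb Ew_x^2/(n(n+2))$. Summing over $i$ gives the bound on $\mathbb E\sum u_i^4$. The last claim follows from Markov's inequality with $k=\lfloor c\beta\rfloor$ and a union bound over $x$. ∎

## 6. Proof of Corollary 3

In this section the constants $K,c'$ may also depend on $W$, $\alpha$ and the parameters in the statement.

Take $L=4r$ with $r\geq 2$. For an index $i$ in block $x$, let $B_x$ be the cube of radius $r$ about $x$. Couple $H_\Lambda$ with a copy of $H$ so that all entries incident to $B_x$ agree. For $\operatorname{Im}z>0$, put $f_i=(H-z)^{-1}e_i$. Then
$$(H_\Lambda-z)1_{B_x}f_i=e_i+b_i,\qquad \|b_i\|\le2\|H_\Lambda\|\,\|1_{\partial_x}f_i\|, \tag{20}$$
where $\partial_x=\{y:r\le|y-x|_\infty\le r+1\}$. Fix a site $y\notin B_0$.

**(a)** Suppose the stated bound holds, and take $z=i\eta$. Let $\mathsf F$ and $\mathsf B$ be the matrices with columns $1_{B_x}f_i$ and $b_i$.

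By Markov's inequality, $\|\mathsf F\|$ is polynomially bounded in $L$ and $\|\mathsf B\|$ is exponentially small in $L$, with probability tending to one uniformly in $\eta$. On this event $(H_\Lambda-z)^{-1}=\mathsf F(1+\mathsf B)^{-1}$. Since $\mathsf F_{y0}=0$,
$$\|(H_\Lambda-z)^{-1}_{y0}\|\le2\|\mathsf F\|\,\|\mathsf B\| .$$
Fix a large $L$ and let $\eta\downarrow0$. This contradicts Theorem 1(b).

**(b)** By (17) and Theorem 2,
$$\mathbb P(\|A^{-1}e_i\|>s)\le s^{-1}\,\mathbb E\,v_x^{-1/2}\le CL^{d/2}/s .$$
A union bound and the Hilbert–Schmidt norm show that
$$\|H_\Lambda^{-1}\|\le KL^{2d},\qquad \|H_\Lambda\|\le KL^{d/2}$$
with probability as close to one as we wish, if $K$ is large. By Theorem 1(b), with probability at least $c$ we also have $\|(H_\Lambda^{-1}e)_y\|\ge c$.

On this event, for $|z|\le c'L^{-4d}$, the resolvent identity gives
$$\|(H_\Lambda-z)^{-1}\|\le2KL^{2d},\qquad \|((H_\Lambda-z)^{-1}e)_y\|\ge c/2 .$$
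Apply $(H_\Lambda-z)^{-1}$ to (20) with $e_i=e$, and look at block $y$, where $1_{B_0}f_i$ vanishes. This gives
$$\|1_{\partial_0}(H-z)^{-1}e\|\ge c'L^{-5d/2}.$$

By Plancherel's theorem, the time average in (b) equals
$$\frac1{\pi T}\int_{\mathbb R}\mathbb E\sum_x|x|^p\,\big\|\big((H-E-i/T)^{-1}e\big)_x\big\|^2\,dE .$$
Choose $L$ comparable to a small multiple of $T^{1/(4d)}$. Keep only $|E|\le1/T$ and $x\in\partial_0$. The result is at least
$$c'T^{-2}L^{p-5d}\ge c'T^{p/(4d)-4}.\qquad∎$$
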